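# No finite-time rupture for the no-slip thin-film equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that positive solutions of the one-dimensional thin-film equation $h_t+(h^nh_{xxx})_x=0$ stay positive and smooth for all time when $n\ge 2.999$. This includes the no-slip case $n=3$. The best previous range, from the mid-1990s, was $n\ge 7/2$. The proof is a maximum principle for a weighted entropy, maximised over all centres and scales.

## 1. Introduction

We consider
$$h_t+(h^nh_{xxx})_x=0\quad\text{on }\mathbb T=\mathbb R/\mathbb Z,\qquad h(0)=h_0>0. \tag{1}$$
For $n=3$ this is the lubrication model of a viscous film driven by surface tension, with no slip on the substrate. The equation has no comparison principle. A basic question is whether the film can *rupture*, that is, whether $\min h$ can reach zero in finite time. King and Bowen [9] describe the identification of the exponent above which rupture is impossible as perhaps the most important of the long-standing open questions about (1).

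**Previous results.** Bernis and Friedman [2] excluded rupture for $n\ge4$. This was improved to $n\ge7/2$ by Bertozzi, Brenner, Dupont and Kadanoff [3] and by Beretta, Bertsch and Dal Passo [1]; see also [4]. Their argument combines the bound on $\int h_x^2$ with the bound on $\int h^{3/2-n}$, the most singular dissipated power entropy. These two bounds exclude zeros only if $n\ge 7/2$.

In the other direction, the recent preprint [10] proves that rupture occurs for $0<n<1$, and quotes $n\ge7/2$ as the known range of positivity. Numerics and formal asymptotics point to the critical value $n=2$ [3, 9].

**Theorem 1.** *Let $n\ge2.999$ and let $h_0\in C^\infty(\mathbb T)$ be positive. Then (1) has a global smooth solution, and*
$$\inf_{t\ge0,\ x\in\mathbb T}h(t,x)>0 .$$
*Moreover, $h(t)$ converges exponentially in $H^1$ to its mean.*

The range $2.999\le n<7/2$ is new. The theorem settles the no-slip case and shows that the critical exponent is strictly less than 3. The number 2.999 has no special meaning, and we do not reach the conjectured value 2. Other periods follow by scaling, and the boundary conditions $h_x=h_{xxx}=0$ by even reflection.

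**Method.** We use two devices that have analogues in Jüngel and Schuchnigg's work on the discrete porous-medium equation [8].

The first is to pass to the variable in which the entropy is linear. Here this is $u=h^{2-n}$. We average $u$ against a two-parameter family of weights, and maximality in the parameters gives linear constraints on $u$.

The second is to add exact "shift terms" to a dissipation density that has no pointwise sign, so that the question becomes an inequality in a few variables. This is the systematic integration by parts of Jüngel and Matthes [7], which we use in its continuous form. It shows that the weighted dissipation has at most two negative directions. The constraints coming from the centre and the scale then rule out negative dissipation.

The outcome is the Morrey-type estimate $\int_J h^{2-n}\le C|J|^{2-n/2}$ for intervals $J$. An $H^1$ function with a zero cannot satisfy it.

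Entropies with singular power weights were used by Fischer [6] to bound waiting times. The supremum over centres and scales is modelled on the entropy of Colding and Minicozzi [5]. All decimal constants below are roundings of explicit elementary expressions.

## 2. Reduction to a functional inequality

Define the $C^{1,1}$ weight $\psi$ and the quadratic form $Q_\mu$ by
$$\psi(x)=\begin{cases}(3-x^2)/2,&|x|\le1,\\ 1/|x|,&|x|\ge1,\end{cases}\qquad Q_\mu(H)=\int_{\mathbb R}H''\,(\psi H'-\mu\psi'H)'\,dx .$$
Put $p=4+4\sqrt3$.

**Proposition 2.** *Let $\beta\in[0.999,1.5]$, $\mu\in[0.4,0.5003]$, $Z\ge1000$ and $\tau=1-1/\beta$. Let $H\in C_c^\infty(\mathbb R)$ be nonnegative, and positive on $[-Z,Z]$. Put $U=H^{-\beta}$ on $[-Z,Z]$. Assume that for all $|\xi|\le\frac12$*
$$\int_{-1}^1\big[3-5x^2+4\xi x-6\tau(1-x^2)\big]U\,dx\ \ge\ \sum_\pm\int_1^Z\Big(\frac2x\mp\frac{4\xi}{x^2}\Big)U(\pm x)\,dx, \tag{C1}$$
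*and that for both choices of sign*
$$\int_{-1}^1\big[3\pm px-(6\tau+1-\beta)(1-x^2)\big]U\,dx\ \ge\ 2\int_1^Z\Big(1+\frac1x\Big)^2U(\mp x)\,\frac{dx}x. \tag{C2}$$
*Then $Q_\mu(H)>0$.*

The proposition is proved in Sections 3–6. We first deduce the theorem from it.

### Proof of Theorem 1

We use the standard local theory (see [2]). There is a unique smooth positive solution on a maximal interval $[0,T)$, and if $T<\infty$ then $\inf_{[0,T)\times\mathbb T}h=0$.

Put $\beta=n-2$, $\mu=1/(n-1)$ and $u=h^{-\beta}$. Then $u_t=\beta h^{1-n}(h^nh_{xxx})_x$. For $\Psi\in C^{1,1}(\mathbb T)$, two integrations by parts give
$$\frac d{dt}\int\Psi u=-\beta(n-1)\int h_{xx}\,(\Psi h_x-\mu\Psi_xh)_x . \tag{2}$$
Mass is conserved, and $\frac d{dt}\int h_x^2=-2\int h^nh_{xxx}^2$. Together with (2) for $\Psi=1$, this gives
$$\sup_{t<T}\Big(\|h\|_{H^1}+\int u\Big)+\int_0^T\!\!\int h_{xx}^2<\infty. \tag{3}$$

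For $n\ge7/2$ it is known that $T=\infty$ [1, 3]. So let $2.999\le n<7/2$. Then $\beta$ and $\mu$ lie in the ranges of Proposition 2.

**Step 1: the weighted entropy.** Fix a smooth, positive, even function $\Gamma$ on $\mathbb T\setminus\{0\}$ with $\Gamma(x)=1/|x|$ for $0<|x|\le\frac14$. Fix $0<R_0\le1/4000$ so small that
$$4R_0|\Gamma'|+R_0^2|\Gamma''|\le2\Gamma\qquad\text{for }\tfrac14\le|x|\le\tfrac12. \tag{4}$$
For $0<R\le R_0$, let $\Psi_R(x)=R^{-1}\psi(x/R)$ if $|x|\le R$, and $\Psi_R=\Gamma$ elsewhere. Define
$$I(t,y,R)=\int_{\mathbb T}\Psi_R(x)\,u(t,y+x)\,dx,\qquad M=R^{\beta/2}I .$$
On compact subintervals of $[0,T)$ we have $M=O(R^{\beta/2}|\log R|)$. So $M$ extends continuously by zero to $R=0$.

**Step 2: constraints at a maximum.** Fix $t$, and suppose that $M(t,\cdot,\cdot)$ has a local maximum at $(y,R)$ with $0<R<R_0$. Write
$$m_j=\int_{-1}^1z^ju(t,y+Rz)\,dz,\qquad \langle g\rangle=\int_{R<|x|\le1/2}g(x)\,u(t,y+x)\,dx .$$
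Direct differentiation gives
$$I=\tfrac32m_0-\tfrac12m_2+\langle\Gamma\rangle,\qquad RI_R=-\tfrac32(m_0-m_2),\qquad RI_y=m_1-R\langle\Gamma'\rangle,$$
$$R^2I_{RR}=3m_0-6m_2,\qquad R^2I_{Ry}=-3m_1,\qquad R^2I_{yy}=-m_0+R^2\langle\Gamma''\rangle .$$
The conditions $M_R=M_y=0$ read $\beta I=3(m_0-m_2)$ and $m_1=R\langle\Gamma'\rangle$. Hence, for every real $\xi$,
$$3m_0-5m_2+4\xi m_1-6\tau(m_0-m_2)=\langle2\Gamma+4\xi R\Gamma'\rangle. \tag{5}$$
For every real $\eta$, the condition $(\eta\partial_R+\partial_y)^2M\le0$ reads
$$\eta^2\Big[3m_2-\tfrac34(2-\beta)(m_0-m_2)\Big]+6\eta m_1+m_0\ge\langle R^2\Gamma''\rangle. \tag{6}$$

Fix a nonnegative $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ on $[-\frac14,\frac14]$. Set
$$H(z)=\chi(Rz)\,h(t,y+Rz),\qquad Z=1/(4R).$$
By (4), for $|\xi|\le\frac12$ the region $|x|\ge\frac14$ contributes nonnegatively to the right side of (5). Dropping it gives (C1).

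Next add (5) with $\xi=\pm1$ to (6) with $\eta=\pm2/\sqrt3$. The left side is that of (C2). On the right side the weight is $2\Gamma\pm4R\Gamma'+R^2\Gamma''$. It equals $2|x|^{-1}(1\mp R/x)^2$ for $R<|x|\le\frac14$, and it is nonnegative for $|x|\ge\frac14$ by (4). This gives (C2).

Proposition 2 now yields $Q_\mu(H)>0$. Compare the integral on the right of (2), for $\Psi=\Psi_R(\cdot-y)$, with $R^{-4}Q_\mu(H)$. After translation and rescaling, the integrands agree on $|x|\le\frac14$. On $|x|\ge\frac14$ their coefficients are bounded independently of $R$. Therefore, at every such maximum,
$$\partial_tM\le C_1\|h(t)\|_{H^2}^2, \tag{7}$$
where $C_1$ depends only on $n$, $\Gamma$ and $\chi$.

**Step 3: the maximum principle.** Suppose $T<\infty$, and let $t_1<T$. Consider
$$M(t,y,R)-\int_0^t\big(1+C_1\|h(t')\|_{H^2}^2\big)\,dt'$$
on $[0,t_1]\times\mathbb T\times[0,R_0]$. By (7), its maximum is not attained at a point with $t>0$ and $0<R<R_0$. On the sets $\{t=0\}$, $\{R=0\}$ and $\{R=R_0\}$, the function $M$ is bounded independently of $t_1$; for the last set we use (3). The subtracted integral is also bounded, by (3). Hence
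$$M\le C_2\quad\text{on }[0,T)\times\mathbb T\times(0,R_0].$$
Since $\Psi_R\ge1/R$ on $[-R,R]$, it follows that
$$\max_{|x-y|\le R}h(t,x)\ge(2/C_2)^{1/\beta}R^{1/2}\qquad\text{for all }t<T,\ y\in\mathbb T,\ R\le R_0. \tag{8}$$

Choose $t_j\to T$ with $\min h(t_j)\to0$. By (3), a subsequence of $h(t_j)$ converges uniformly to some $h_*\in H^1(\mathbb T)$, and $h_*(y)=0$ for some $y$. The limit $h_*$ satisfies (8). But
$$\max_{|x-y|\le R}h_*\le R^{1/2}\|h_*'\|_{L^2(y-R,\,y+R)}=o(R^{1/2})\qquad(R\to0).$$
This contradiction shows that $T=\infty$.

**Step 4: large times.** Let $n\ge2.999$. By (3) and Poincaré's inequality, the nonincreasing function $\int h_x^2$ is integrable in time. So it tends to zero, and $h$ tends uniformly to its positive mean. Thus $\inf h>0$. Finally,
$$\frac d{dt}\int h_x^2\le-2(2\pi)^4(\inf h)^n\int h_x^2,$$
which gives exponential convergence. ∎

## 3. Systematic integration by parts

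We prove Proposition 2 by contradiction, so assume $Q_\mu(H)\le0$.

The form $Q_\mu$ is affine in $\mu$, and (C1) and (C2) do not involve $\mu$. So we may assume $\mu\in\{0.4,\ 0.5003\}$. The hypotheses are invariant under reflection and under multiplication of $H$ by a positive constant. So we may also assume
$$H(0)=1,\qquad b:=H'(0)\ge0 .$$

### Notation

Set
$$k=\sqrt{4+3\mu},\quad \varepsilon=k-2,\quad \nu=\frac{3\mu-1}2,\quad c=\frac3{2(2+\mu)},\quad \gamma=\frac{3(1-\mu)}{2+\mu},\quad \omega_j=\frac1{k+j}.$$
Note that $3\mu=4\varepsilon+\varepsilon^2$. To five decimals:

| $\mu$ | $\varepsilon$ | $c$ | $\gamma$ | $\omega_1$ | $\omega_2$ |
|---|---|---|---|---|---|
| 0.4 | 0.28035 | 0.625 | 0.75 | 0.30485 | 0.23363 |
| 0.5003 | 0.34540 | 0.59993 | 0.59957 | 0.29892 | 0.23013 |

To $f\in C_c^\infty([0,\infty))$ we attach the following quantities, all linear in $f$. On $[0,1]$, define numbers $s,a$ and a function $v$ by
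$$f'(x)=s+2ax+v(x),\qquad v(0)=v(1)=0,$$
so that $s=f'(0)$. Put
$$d_0=\int_0^1v,\qquad d_1=\int_0^1xv,\qquad \alpha=a-cs+\gamma d_1,$$
$$A=f(1)=f(0)+s+a+d_0,\qquad B=f'(1)=s+2a .$$
On $[1,\infty)$, write $f(x)=x^2\phi(\sigma)$ with $\sigma=\log x$, and put $q=\ddot\phi+k\dot\phi$. Then $\phi(0)=A$ and $\dot\phi(0)=B-2A$.

We also define
$$\rho=\|v'\|_{L^2(0,1)},\qquad \|q\|=\|q\|_{L^2(0,\infty)},\qquad N(f)^2=\alpha^2+0.3\rho^2+0.4\|q\|^2 .$$

For $L\in L^1(0,1)$, let $\|L\|_*$ be the best constant in $|\int Lv|\le\|L\|_*\|v'\|_{L^2}$ on $H_0^1(0,1)$. Then $\|L\|_*^2$ is the variance on $[0,1]$ of a primitive of $L$. Equivalently,
$$\|L\|_*^2=\iint\big(\min(x,y)-xy\big)L(x)L(y)\,dx\,dy. \tag{9}$$
Expanding the primitive in Legendre polynomials gives
$$\|l_0+l_1x+l_2x^2\|_*^2=\frac{(l_0+l_1/2+3l_2/10)^2}{12}+\frac{(l_1+l_2)^2}{720}+\frac{l_2^2}{25200}. \tag{10}$$

Finally, let $f_\pm(x)=H(\pm x)$ for $x\ge0$, and $N_\pm=N(f_\pm)$.

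**Lemma 3.** $N_+^2+N_-^2\le r(b)^2$, *where* $r(b)=\sqrt{0.1+1.52\,b^2}$.

*Proof.* We have $Q_\mu(H)=Q^+(f_+)+Q^+(f_-)$, where $Q^+$ is the same integral taken over $(0,\infty)$.

On $(0,1)$ the integrand of $Q^+(f)$ is
$$f''\big(\psi f''-(1-\mu)xf'+\mu f\big)=\psi f''^2-\nu f'^2+\Big(\mu ff'-\tfrac{1-\mu}2xf'^2\Big)'.$$
On $(1,\infty)$ the integrand with respect to $d\sigma$ is
$$(\ddot\phi+3\dot\phi+2\phi)\big(\ddot\phi+(2+\mu)\dot\phi\big)=q^2+\frac d{d\sigma}\Big[\big(\tfrac{5+\mu}2-k\big)\dot\phi^2+2\phi\dot\phi+(2+\mu)\phi^2\Big].$$
Let $f(0)=1$. Integrating and collecting the boundary terms gives
$$Q^+(f)=\int_0^1(\psi f''^2-\nu f'^2)-(1-\varepsilon)B^2+\varepsilon^2A(B-A)-\mu s+\|q\|^2 .$$
We insert
$$\int_0^1\psi f''^2=\tfrac{16}3a^2+4ad_1+\int_0^1\psi v'^2,$$
$$\int_0^1f'^2=s^2+2as+\tfrac43a^2+2sd_0+4ad_1+\int_0^1v^2,$$
$$A(B-A)=a^2-(1+d_0)^2+s(a-1-d_0).$$
The terms containing $a$ add up to
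$$(2+\mu)a^2-3as+6(1-\mu)ad_1=(2+\mu)\big[\alpha^2-(cs-\gamma d_1)^2\big].$$
With $L_1(x)=3\gamma x-2\nu-\varepsilon^2$, we obtain
$$Q^+(f)=(2+\mu)\alpha^2+\|q\|^2+D+\int_0^1(sL_1-2\varepsilon^2)v-\varepsilon^2-(\mu+\varepsilon^2)s-\tfrac12\big[(1+\varepsilon)^2+3c\big]s^2,$$
where
$$D=\int_0^1(\psi v'^2-\nu v^2)-\varepsilon^2d_0^2-(2+\mu)\gamma^2d_1^2 .$$

A third shift term controls $D$. The identity
$$(1-x^2)v'^2-2v^2=(1-x^2)(v'-v/x)^2+\big((1-x^2)v^2/x\big)'$$
shows that $\int_0^1\psi v'^2\ge\rho^2+\int_0^1v^2$. We also have $d_0^2\le\int v^2$, $d_1^2\le\frac13\int v^2$, and $\nu+\varepsilon^2+\frac13(2+\mu)\gamma^2<0.7$. Hence $D\ge\rho^2$.

Next,
$$\int_0^1(sL_1-2\varepsilon^2)v\ge-\tfrac14\rho^2-\|sL_1-2\varepsilon^2\|_*^2 .$$
Now sum over $f_\pm$, for which $s=\pm b$. The terms linear in $s$ cancel, and we get
$$0\ge Q_\mu(H)\ge\sum_\pm\Big[(2+\mu)\alpha_\pm^2+\tfrac34\rho_\pm^2+\|q_\pm\|^2\Big]-2r_0-2r_1b^2,$$
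where
$$r_0=\varepsilon^2+\tfrac13\varepsilon^4,\qquad r_1=\tfrac12\big[(1+\varepsilon)^2+3c\big]+\|L_1\|_*^2 .$$
We evaluate these using (10).

- For $\mu=0.4$: $r_0<0.081$ and $r_1<0.81965+0.9375+0.06674<1.824$.
- For $\mu=0.5003$: $r_0<0.125$ and $r_1<0.90506+0.89990+0.01099<1.824$.

Dividing by $2.4$ in the first case and by $2.5$ in the second proves the lemma. ∎

## 4. Linear functionals controlled by $N$

We write $O^*(X)$ for a quantity of absolute value at most $X$. Put
$$\ell_j(f)=\int_1^\infty f(x)\,x^{-3-j}\,dx\quad(j=1,2),\qquad V(x)=\tfrac13x-0.341x^2+0.05x^4 .$$

**Lemma 4.** *Let $f\in C_c^\infty([0,\infty))$ and $N=N(f)$.*

**(a)** *For $0\le x\le1$ we have $f(x)=f(0)+s(x+cx^2)+E(x)$, where*
$$E(x)=\alpha x^2+O^*\big(x\sqrt{V(x)}\,\rho\big),\qquad |E(x)|\le1.07\,x^{3/2}N.$$

**(b)** *For $0<t\le m\le0.276$,*
$$\frac{f(m+t)-f(m-t)}{2t}=(1+2cm)s+O^*(0.945N).$$

**(c)** *If $f(0)=1$ and $s\le0$, then $\ell_1(f)\le0.403+1.3s+1.06N$.*

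**(d)** *If $f(0)=1$ and $s=0$, then*
$$F_e(f):=\int_0^1(3-5x^2)f-2\ell_1(f)\ge0.528-\sqrt{4.55}\,N.$$

**(e)** *If $f(0)=0$ and $s\ge0$, then*
$$F_o(f):=\int_0^1xf+\ell_2(f)\ge1.168s+\tfrac34\alpha-0.12\rho-0.0585\|q\|.$$

*Proof.* Throughout we substitute $a=\alpha+cs-\gamma d_1$.

*Parts (a) and (b).* For $0<t\le m\le\frac12$, the difference quotient in (b) equals
$$(1+2cm)s+2m\alpha+\int_0^1Lv,\qquad L(y)=\tfrac1{2t}\mathbf 1_{[m-t,m+t]}(y)-2\gamma my .$$
By (9),
$$\|L\|_*^2=m-m^2-\tfrac13t-\tfrac23\gamma m^2(1-m^2-t^2)+\tfrac4{45}\gamma^2m^2 .$$
This is decreasing in $\gamma$ on $[0.599,0.75]$, so
$$\|L\|_*^2\le m-\tfrac13t-1.367m^2+0.4m^2(m^2+t^2).$$
For $m=t=x/2$ the right side is at most $V(x)$, and $x^2+V(x)/0.3\le1.07^2x$. Cauchy–Schwarz gives (a). For $t\le m\le0.276$ the right side is at most $0.175$, and $4m^2+0.175/0.3<0.945^2$. This gives (b).

*A formula for $\ell_j$.* We have $\ell_j=\int_0^\infty e^{-j\sigma}\phi\,d\sigma$. Integration by parts gives
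$$\int_0^\infty e^{-j\sigma}q\,d\sigma=(k+j)(j\ell_j-A)-(B-2A).$$
Therefore
$$j\ell_j=a+(1-2\omega_j)\big(f(0)+d_0\big)+(1-\omega_j)s+O^*\big(\omega_j\|q\|/\sqrt{2j}\big). \tag{11}$$

*Part (c).* By (10), $\|1-2\omega_1-\gamma x\|_*\le0.038$. So (11) gives
$$\ell_1=(1-2\omega_1)f(0)+(1-\omega_1+c)s+\alpha+O^*\big(0.038\rho+0.216\|q\|\big). \tag{12}$$
Now use $1-2\omega_1<0.403$, $1-\omega_1+c>1.3$, and $1+0.038^2/0.3+0.216^2/0.4<1.06^2$.

*Part (d).* Since $\int_0^1(3-5x^2)x^2\,dx=0$, we have
$$\int_0^1(3-5x^2)f=\tfrac43+\int_0^1L_0v,\qquad L_0(x)=\tfrac43-3x+\tfrac53x^3 .$$
The primitive $\frac43x-\frac32x^2+\frac5{12}x^4$ has mean $\frac14$ and mean square less than $0.0685$. So $\|L_0\|_*<0.078$. By (12),
$$F_e\ge4\omega_1-\tfrac23-2\alpha-0.154\rho-0.432\|q\|.$$
Now use $4\omega_1-\frac23>0.528$ and $4+0.154^2/0.3+0.432^2/0.4<4.55$.

*Part (e).* Here $\int_0^1xf=\frac s3+\frac a4+\frac12\int_0^1(1-x^2)v$. With (11) this gives
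$$F_o=\Big(\tfrac56-\tfrac12\omega_2+\tfrac34c\Big)s+\tfrac34\alpha+\int_0^1\Big(1-\omega_2-\tfrac34\gamma x-\tfrac12x^2\Big)v+O^*\big(\tfrac14\omega_2\|q\|\big).$$
The coefficient of $s$ exceeds $1.168$. By (10), the kernel has $\|\cdot\|_*^2<0.0143<0.12^2$. Finally $\omega_2/4<0.0585$. ∎

We will use the following elementary facts:
$$r(b)^2\le1.92\,b^2\le(1.386\,b)^2\ \ \text{for }b\ge\tfrac12,\qquad 1+0.599x-1.484\sqrt x\ge0.08\ \ \text{for }x\ge0 . \tag{13}$$
Note also that $1.07\cdot1.386<1.484$.

## 5. The case $0\le b\le\frac12$

In this case we contradict (C1) with $\xi=b$. Let $K(x)=4(1-x^2)$.

**Step 1: a pointwise bound.** We claim that
$$3-5x^2+4bx\le K(x)\big(H(x)-0.01\big)\qquad(|x|\le1). \tag{14}$$
By Lemmas 3 and 4(a),
$$H(x)\ge\underline H(x):=1+b(x+cx|x|)-1.07\,r(b)\,|x|^{3/2}.$$
The function $\underline H$ is concave in $b$. So it suffices to prove (14), with $\underline H$ in place of $H$, for $b=0$ and $b=\frac12$.

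- Let $b=0$. Then $\underline H\ge1-0.34|x|$. The right side of (14) minus the left side is at least $0.96-1.36|x|+x^2>0$.

- Let $b=\frac12$ and $x\ge0$. Then $\underline H\ge1+0.04x$ by (13). After cancelling the factor $1-x$, we need $3+5x\le4(1+x)(0.99+0.04x)$. This holds on $[0,1]$.

- Let $b=\frac12$ and $x=-t\le0$. Using $t^{3/2}\le(t+t^2)/2$, we get $\underline H\ge1-0.875t-0.75t^2$. After cancelling the factor $1+t$, we need
$$4(1-t)(0.99-0.875t-0.75t^2)-(3-5t)=0.96-2.46t+0.5t^2+3t^3\ge0 .$$
This holds because $3t^3+0.48+0.48\ge2.6t$ by the AM–GM inequality.

**Step 2: linearising the left side of (C1).** Let
$$\kappa(x)=3-5x^2+4bx-6\tau(1-x^2).$$
Since $\tau\ge-0.0011$, (14) gives $\kappa\le K\cdot(H-\tau_+)$, where $\tau_+=\max(\tau,0)$.

The remainder $\mathcal R=H^{-\beta}-1+\beta(H-1)$ is nonnegative and convex in $\beta$. At $\beta=0,1,2$ it equals $0$, $(H-1)^2/H$ and $(H-1)^2(2H+1)/H^2$ respectively. Linear interpolation gives
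$$\mathcal R\le\beta(H-1)^2(H+\tau_+)/H^2 .$$
Therefore $\kappa\mathcal R\le\beta K(H-1)^2$. That is,
$$\kappa U\le\kappa-\beta\kappa(H-1)+\beta K(H-1)^2\qquad\text{on }[-1,1].$$
Put $f_e=\frac12(f_++f_-)$ and $f_o=\frac12(f_+-f_-)$. Half the left side of (C1) is then at most
$$\tfrac43-4\tau-\beta\int_0^1\big[3-5x^2-6\tau(1-x^2)\big](f_e-1)-4\beta b\int_0^1xf_o+\beta\int_0^1K\big[(f_e-1)^2+f_o^2\big]. \tag{15}$$

**Step 3: linearising the right side of (C1).** By convexity of $H\mapsto H^{-\beta}$,
$$U(\pm x)\ge(1+\beta)x^{-3\beta/(1+\beta)}-\beta x^{-3}f_\pm(x)\qquad(1\le x\le Z).$$
The weights $2/x\mp4b/x^2$ and the functions $f_\pm$ are nonnegative. So we may extend the integrals containing $f_\pm$ to $(1,\infty)$. Half the right side of (C1) is thus at least
$$\frac{2(1+\beta)^2}{3\beta}\big(1-Z^{-3\beta/(1+\beta)}\big)-2\beta\ell_1(f_e)+4\beta b\,\ell_2(f_o). \tag{16}$$

Define
$$\mathcal F=F_e(f_e)+4bF_o(f_o)-\int_0^1K\big[(f_e-1)^2+f_o^2\big].$$
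Compare (15) with (16), divide by $\beta$, and use $1/\beta=1-\tau$. The term containing $Z$ contributes less than $0.001$. We obtain
$$\mathcal F\le0.001-\tfrac83\tau+\tfrac{10}3\tau^2+6\tau\int_0^1(1-x^2)(f_e-1).$$

Let $N_e=N(f_e)$ and $N_o=N(f_o)$. By Lemma 3 and the parallelogram law,
$$N_e^2+N_o^2\le0.05+0.76b^2\le0.24. \tag{17}$$
Lemma 4(a) then gives $6\int_0^1(1-x^2)|f_e-1|\le6\cdot\frac8{45}\cdot1.07N_e<0.6$. Since $-0.0011\le\tau\le\frac13$, we conclude that
$$\mathcal F\le0.005. \tag{18}$$

**Step 4: a lower bound for $\mathcal F$.** From $\int_0^1Kx^j=8/((j+1)(j+3))$ we get
$$1.07^2\int_0^1Kx^3<0.382,\qquad \int_0^1K(x+cx^2)^2<1.04,\qquad \int_0^1Kx^2V<0.04 .$$
Let $\alpha_o,\rho_o,q_o$ be the quantities attached to $f_o$. Since $f_o(0)=0$ and $f_o'(0)=b$, Lemma 4(a) and Cauchy–Schwarz give
$$\int_0^1K(f_e-1)^2\le0.382N_e^2,$$
$$\int_0^1Kf_o^2\le1.04b^2+2b\Big(\tfrac13+\tfrac8{35}c\Big)\alpha_o+0.408\,b\rho_o+0.382N_o^2 .$$
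We combine these with Lemma 4(d) and (e). The total coefficient of $b\alpha_o$ is $3-2(\frac13+\frac8{35}c)$, which lies in $(0,2.06)$. Moreover,
$$2.06|\alpha_o|+0.888\rho_o+0.234\|q_o\|\le\sqrt{7.1}\,N_o .$$
Using (17), we obtain
$$\begin{aligned}\mathcal F&\ge0.528+3.632b^2-\sqrt{4.55}\,N_e-\sqrt{7.1}\,bN_o-0.382(N_e^2+N_o^2)\\&\ge0.508+3.34b^2-\sqrt{(4.55+7.1b^2)(0.05+0.76b^2)} .\end{aligned}$$
Finally,
$$(0.5+3.34b^2)^2-(4.55+7.1b^2)(0.05+0.76b^2)=0.0225-0.473b^2+5.7596b^4 .$$
This quadratic in $b^2$ has negative discriminant, so it is positive. Hence $\mathcal F\ge0.008$, which contradicts (18).

## 6. The case $b\ge\frac12$

In this case we contradict (C2) with the upper sign. Call its left side $\mathcal C$ and its right side $\mathcal T$. Put $\delta=\max(\beta-1,0)$, so that $0\le\delta\le\frac12$.

**Step 1: monotonicity properties of $H$.** By Lemma 3 and (13), $N_\pm\le1.386b$. Lemma 4(a) and (13) then give
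$$H(-x)\le1\le H(x)\qquad(0\le x\le1). \tag{19}$$
Let $m=3.006/p$, which lies in $(0.275,0.276)$. Then $1+2cm>1.329>0.945\cdot1.386$. So Lemma 4(b), applied to $f_-$, gives
$$H(-m-t)\le H(-m+t)\qquad(0\le t\le m). \tag{20}$$

We also have $b<4$. Otherwise $r(b)\le1.236b$, and Lemma 4(a) would give $H(-1)\le1-1.599b+1.07\cdot1.236b<0$.

**Step 2: an upper bound for $\mathcal C$.** The number $6\tau+1-\beta=(\beta-1)(6/\beta-1)$ is at least $3\delta$ if $\beta\ge1$, and at least $-0.006$ if $\beta<1$. Hence
$$\mathcal C\le\int_{-1}^1wU,\qquad w(x)=p(x+m)-3\delta(1-x^2).$$
By (20), $\int_{-2m}^0(x+m)U\le0=\int_{-2m}^0(x+m)$. By (19), $U\ge1$ on $[-1,0]$. Together these give $\int_{-1}^0wU\le\int_{-1}^0w$. Therefore
$$\mathcal C\le6.012-4\delta-\int_0^1w\,(1-U). \tag{21}$$
On $[0,1]$ we have $w>0$ and, by (19), $U\le1$.

**Step 3: a lower bound for $\mathcal T$.** We claim that
$$\ell_1(f_-)\le\ell\ \text{ and }\ 0.371\le\ell\le0.488\quad\Longrightarrow\quad\mathcal T\ge\frac{2.27}\ell\,(1-0.6\delta). \tag{22}$$
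In the variable $t=1/x$,
$$\mathcal T=2\int_{1/Z}^1(1+t)^2t^{-1}f_-(1/t)^{-\beta}\,dt,\qquad \ell_1(f_-)=\int_0^1t^2f_-(1/t)\,dt .$$
Hölder's inequality gives
$$\mathcal T\ge2\ell^{-\beta}\Big(\int_{1/Z}^1G\Big)^{1+\beta},\qquad G(t)=(1+t)^{2/(1+\beta)}\,t^{(2\beta-1)/(1+\beta)} .$$
We have $\int_0^{1/Z}G<2.2\cdot10^{-5}$ and $\int_0^1G\ge\frac59$. So replacing the lower limit $1/Z$ by $0$ costs at most a factor $0.9999$.

Let $\mathbb E$ denote expectation for the probability density $\frac{15}{16}(1+t)\sqrt t$ on $[0,1]$. Put $g(t)=(1+t)t^{-3/2}$ and $\Lambda=\mathbb E\log g$. By Jensen's inequality,
$$\int_0^1G=\tfrac{16}{15}\,\mathbb E\,g^{(1-\beta)/(1+\beta)}\ge\tfrac{16}{15}\,e^{\Lambda(1-\beta)/(1+\beta)}.$$
Hence
$$\mathcal T\ge0.9999\cdot\frac{512}{225\,\ell}\Big(\tfrac{15}{16}e^\Lambda\ell\Big)^{1-\beta}.$$
We have $\mathbb E\,t=\frac9{14}$ and $\frac32\mathbb E\log(1/t)=0.85$. So $e^{0.85}\le e^\Lambda\le\frac{23}{14}e^{0.85}$, and
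$$0.8\le\tfrac{15}{16}e^\Lambda\ell\le1.77<e^{0.6}.$$
The last factor in the bound for $\mathcal T$ is therefore at least $1-0.6\delta$ if $\beta\ge1$, and at least $0.9997$ if $\beta<1$. This proves (22).

**Step 4: conclusion.** By Lemma 4(c),
$$\ell_1(f_-)\le0.403-1.3b+1.06N_- . \tag{23}$$

*Suppose $N_+\ge\frac34b$.* Then $N_-^2\le(1.92-0.5625)b^2$ by Lemma 3 and (13). So (23) gives $\ell_1(f_-)\le0.403-0.064b\le0.371$. By (22) and (21),
$$\mathcal T\ge6.11-3.7\delta>6.012-4\delta\ge\mathcal C .$$

*Suppose $N_+\le\frac34b$.* By Lemma 4(a), for $0\le x\le1$,
$$H(x)\ge1+bx\big(1+0.599x-0.8025\sqrt x\big)\ge1+0.365x .$$
By convexity, $U(x)\le(1+0.365x)^{-0.999}\le1-0.267x$. So (21) gives
$$\mathcal C\le6.012-4\delta-0.267\Big(1.503+\tfrac p3-\tfrac34\delta\Big)\le4.64-3.7\delta .$$
The function $0.403-1.3b+1.06\,r(b)$ is convex in $b$, and it is less than $0.488$ at $b=\frac12$ and at $b=4$. So (23) gives $\ell_1(f_-)\le0.488$. By (22),
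$$\mathcal T\ge4.65-2.8\delta>\mathcal C .$$

In both cases (C2) fails. Together with Section 5, this shows that $Q_\mu(H)\le0$ is impossible. Proposition 2, and with it Theorem 1, is proved. ∎
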